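\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\I{\iota}
\def\Ad{\mathrm{Ad}}
\def\Av{\mathrm{Av}}
\def\Kl{\mathrm{Kl}}
\def\dist{\mathrm{dist}}
\def\cW{\mathcal{W}}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cY{\mathcal{Y}}
\def\cI{\mathcal{I}}
\def\cC{\mathcal{C}}
\def\sW{\mathsf{W}}
\def\eps{\varepsilon}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\lier}[1]{\mathfrak{#1}_{0}}

\title{Regularity of Bessel distributions on real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The matrix coefficient of two continuous Whittaker functionals is called a Bessel distribution. It is proved that the Bessel distributions of a real reductive group, quasi-split or not, are locally integrable functions. This is the counterpart for Whittaker models of Harish-Chandra's regularity theorem for characters. Also proved are the existence of the kernel functions of the Kuznetsov formula on all relevant Bruhat cells, the density of the regular Kloosterman integrals, and the regularity theorem for quasi-split $p$-adic groups.
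\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of real points of a connected reductive algebraic group over $\R$. Complex groups are included by restriction of scalars. Let $G=\bar NAK$ be an Iwasawa decomposition and $N$ the subgroup opposite to $\bar N$, which we assume non-trivial. Fix non-degenerate unitary characters $\eta$ of $N$ and $\eta'$ of $\bar N$. A continuous $\eta'$-equivariant functional $\lambda'$ on a Casselman--Wallach representation $\pi$ attaches to each vector $v$ the Whittaker function $\langle\lambda',\pi(g)v\rangle$. If $v$ is replaced by an $\eta$-equivariant distribution vector $\lambda$, one obtains a generalized function $J(g)=\langle\lambda',\pi(g)\lambda\rangle$ satisfying
\begin{equation}\label{eq:equiv}
J(\bar ngn)=\eta'(\bar n)\,J(g)\,\eta(n)\qquad(\bar n\in\bar N,\ n\in N).
\end{equation}
It is called a Bessel distribution of $\pi$ (\cite{GK}, \cite{Sh}).

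Whittaker functions are the archimedean factors of Fourier coefficients of automorphic forms, and many of them have been computed for this reason. The discrete series of $SU(2,2)$ were treated by Hayata and Oda \cite{HO}, and those of $Spin(2n,2)$ by Taniguchi \cite{T}. In the latter case, when continuous Whittaker models exist, their dimension is a sum of dimensions of representations of $Spin(2n-3)$, so the Bessel distributions of $\pi$ form a matrix. Each such formula concerns one family of groups and one $K$-type. A Bessel distribution involves no choice of $K$-type, and the Whittaker functions of an irreducible $\pi$ are recovered from it by convolution. For $SL(2,\R)$ it is the classical Bessel function in the formulas of Petersson and Kuznetsov (\cite{CP}).

Bessel distributions are to the Kuznetsov formula what characters are to the Selberg trace formula. Harish-Chandra's theory therefore suggests three basic questions. Is $J$ a locally integrable function? Are the orbital integrals, which here are Kloosterman integrals, given by kernel functions on the spectrum? Are the regular orbital integrals dense among the distributions satisfying \eqref{eq:equiv}? In this paper we answer all three affirmatively.

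For quasi-split groups, Baruch \cite{B2} proved that $J$ is a function on the open Bruhat cell. The difficulty lies at the boundary of this cell, where the function is in general unbounded and rapidly oscillating. Over archimedean fields, local integrability was proved for $GL(2)$ and related groups in \cite{BM} and \cite{CQ}; we know of no earlier proof in higher rank. Over $p$-adic fields it was proved for $GL(2)$ and $GL(3)$ in \cite{B1}, \cite{B3}, and Miao \cite{Mi} deduced the local integrability of the Bessel functions of $GL(n,\mathbb{Q}_p)$ from bounds for Kloosterman sums. A preprint of Chai \cite{Ch}, which we do not use, states the result for split $p$-adic groups. For $GL(n,\R)$, the second question is the weak form of Buttcane's conjecture on the interchange of integrals, which he verified for $n\le4$ (\cite{Bu}). The third was answered for $p$-adic $GL(n)$ by Jacquet \cite{J}.

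The plan of the paper is the following. In \S\ref{sec:group} we collect facts about Bruhat cells. In \S\ref{sec:general} we recall results of Casselman, Hecht and Mili\v{c}i\'c and of Wallach, and write a Bessel distribution as a limit of truncated integrals over $N$ of a Whittaker function. In \S\ref{sec:radial} we study the radial part of the action of $\lie n$. It shows that the Whittaker function may be replaced by one which decreases rapidly on the domain of integration. The main theorem is proved in \S\ref{sec:regularity}.

\begin{theorem}[Theorem~\ref{thm:regularity}]\label{thm:A}
There is $\delta>0$ with the following property. Let $J$ be a $Z(\lie g)$-finite distribution of moderate growth on $G$ satisfying \eqref{eq:equiv}, for example a Bessel distribution of any Casselman--Wallach representation. Then $J$ is a function in $L^{1+\delta}_{\mathrm{loc}}(G)$, and it is real analytic on the open Bruhat cell.
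\end{theorem}

The other two questions are treated in \S\ref{sec:Kloosterman}. Let $L$ be the centralizer of $A$ in $G$. For a Weyl group element $w$, put $N_w=N\cap w^{-1}\bar Nw$. An element $g\in Lw$ is called \emph{relevant} if $\eta'(gng^{-1})=\eta(n)$ for all $n\in N_w$.

\begin{theorem}[Theorem~\ref{thm:kernel}]
Let $g\in Lw$ be relevant. The integral
\[
O_g(W)=\int_{N_w\backslash N}W(gn)\,\eta(n)^{-1}\,dn
\]
extends continuously from rapidly decreasing Whittaker functions to those of uniform moderate growth. Hence it commutes with the formation of wave packets. If $G$ is quasi-split and $\eta$ is conjugate to $\eta'$ by the longest element $w_0$, then $O_g(W)=j_\pi(g)W(w_0)$ on the Whittaker model of each irreducible generic $\pi$, for a scalar $j_\pi(g)$.
\end{theorem}

\begin{theorem}[Theorem~\ref{thm:density}]
Let $f$ be a Schwartz function on $G$ whose regular Kloosterman integrals
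\[
\Kl(f;l)=\int_{\bar N\times N}f(\bar nln)\,\eta'(\bar n)\eta(n)\,d\bar n\,dn\qquad(l\in L)
\]
all vanish. Then every distribution of moderate growth satisfying \eqref{eq:equiv} vanishes at $f$.
\end{theorem}

The proof of Theorem~\ref{thm:A} uses no explicit formula and no uniqueness of Whittaker models. The cancellation comes from Plancherel's theorem on the real line. In \S\ref{sec:padic} we carry the argument over to $p$-adic fields.

\begin{theorem}[Theorem~\ref{thm:padic}]
The Bessel distribution of an irreducible generic representation of a quasi-split reductive group over a finite extension of $\mathbb{Q}_p$ is a locally integrable function.
\end{theorem}

Two ideas are borrowed. The reduction in \S\ref{sec:radial} is an archimedean version of the stability theorems of Baruch \cite{B4} and of Lapid and Mao \cite{LM1}, and its proof follows the Bruhat filtration method of \cite{CHM}. The device of integrating over the kernel of the additive character, and then taking a Fourier transform in one variable, is due to Sakellaridis and Venkatesh \cite[\S6.3]{SV}. Estimates close to Lemma~\ref{lem:level} are found there and in \cite{LM2}, \cite{BP}.

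We close this section with some conventions. The Lie algebra of $G$ is $\lier g$, its complexification is $\lie g$, and likewise for other groups. Right translation is denoted by $R$, and $\|\cdot\|\ge2$ is an algebraic norm on $G$. The Schwartz space $\cS(G)$ consists of the functions all of whose derivatives are $O(\|g\|^{-m})$ for every $m$. A distribution has \emph{moderate growth} if it extends continuously to $\cS(G)$. A character and its differential are denoted by the same letter, and $\I=\sqrt{-1}$. The letters $b,C$ stand for positive constants which may change from line to line.

\section{The group $G$ and its Bruhat cells}\label{sec:group}

\subsection{Structure of $G$}

Write $L=MA$ with $M=L\cap K$, and $\bar P=L\bar N$. Let $\Pi$ be the set of simple restricted roots for $N$, and $\rho$ half the sum of the positive roots, counted with multiplicity. Elements of the little Weyl group $\sW$ are represented in $K$.

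We write $\eta=e^{\I\xi}$, where $\xi:N\to\R$ is a homomorphism. Non-degeneracy means that $\xi$ is non-zero on each simple root space. Choose $h\in\lier a$ with $\alpha(h)=1$ for all $\alpha\in\Pi$, and put $a_t=\exp((\log t)h)$ and $q=2\rho(h)$. Then
\[
\xi(a_tna_t^{-1})=t\,\xi(n),\qquad d(a_tna_t^{-1})=t^q\,dn .
\]
For a function $u$ on $N$, let $u^\natural(x)$ be its integral over the coset $\xi^{-1}(x)$ of $\ker\xi$, normalized so that $\int_Nu=\int_\R u^\natural$.

For $g=\bar nak$, put $H(g)=\log a$ and $\Psi(g)=e^{-\rho(H(g))}$. We have $|H(gg')-H(g)|\le C\log\|g'\|$, and $\Psi\le1$ on $N$. By the Gindikin--Karpelevich formula,
\begin{equation}\label{eq:GK}
\int_{N\cap wNw^{-1}}\Psi(n)^{1+s}\,dn<\infty\qquad(s>0,\ w\in\sW).
\end{equation}
On the open cell $\Omega=\bar NLN$ define $\tau(\bar nln)=\Psi(l)$. Thus
\begin{equation}\label{eq:tau}
\Psi(gn)=\tau(g)\,\Psi(n_0n)\qquad\text{for }g=\bar nln_0\in\Omega,\ n\in N .
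\end{equation}

\begin{lemma}\label{lem:tau}
Let $0<s<1$. Then $\tau(g)^{1-s}\|g\|^{-b}$ is integrable on $G$ for large $b$.
\end{lemma}

\begin{proof}
Since $\tau(\bar nak)=\Psi(a)\tau(k)$, it suffices to integrate over $K$. If $k(n)$ is the $K$-component of $n\in N$, then $\tau(k(n))=\Psi(n)^{-1}$. Hence
\[
\int_K\tau^{1-s}\,dk=C\int_N\tau(k(n))^{1-s}\,\Psi(n)^2\,dn=C\int_N\Psi^{1+s}\,dn<\infty. \qedhere
\]
\end{proof}

\subsection{Bruhat cells and minors}

For $\alpha\in\Pi$, let $\lier n^\alpha$ be the sum of the root spaces of the positive roots which involve $\alpha$, and let $\mathrm{pr}_\alpha:\lier g\to\lier n^\alpha$ be the $A$-equivariant projection. Put
\[
\Delta_\alpha(g)=\det\bigl(\mathrm{pr}_\alpha\circ\Ad(g)|_{\lier n^\alpha}\bigr).
\]
This polynomial is left $\bar N$-invariant and right $N$-invariant. It satisfies $\Delta_\alpha(ag)=\Delta_\alpha(ga)=a^{\mu_\alpha}\Delta_\alpha(g)$, where $\mu_\alpha$ is the sum of the roots in $\lier n^\alpha$. Let $H_G(g)$ be the central component of $H(g)$, and put
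\[
\Delta=\bigl((\Delta_\alpha)_{\alpha\in\Pi},H_G\bigr),\qquad G_B=\{g\in G\mid|\Delta(g)|\le B\}.
\]
Each $G_B$ is stable under $\bar N\times N$, and each compact set lies in some $G_B$.

The cells $C_w=K\cap\bar PwN$ are Nash submanifolds of $K$. The boundary of a cell is a union of cells of smaller dimension. Let $\sW^\alpha$ be the complement of the subgroup generated by the reflections in $\Pi\setminus\{\alpha\}$. As $\Delta_\alpha(w)\ne0$ exactly when $w$ preserves $\lier n^\alpha$,
\begin{equation}\label{eq:zeros}
\{k\in K\mid\Delta_\alpha(k)=0\}=\bigcup_{w\in\sW^\alpha}C_w .
\end{equation}
The next lemma is a form of a well-known lemma of Steinberg.

\begin{lemma}\label{lem:weyl}
If $w\in\sW^\alpha$, there is $\gamma\in\Pi$ such that $w\gamma<0$ and $-w\gamma\notin\Pi\setminus\{\alpha\}$.
\end{lemma}

\begin{proof}
Let $I=\{\gamma\in\Pi\mid w\gamma<0\}$, and suppose $-wI\subset\Pi\setminus\{\alpha\}$. Let $w_I$ be the longest element of the group generated by the reflections in $I$. Then $ww_I$ maps $I$ to positive roots. If $\gamma\in\Pi\setminus I$, the positive root $w\gamma$ is not in the span of $wI$, so it involves a simple root outside $-wI$. Since $ww_I\gamma-w\gamma$ lies in that span, $ww_I\gamma>0$. Therefore $w=w_I$. Then $I=-wI$ does not contain $\alpha$, contrary to $w\in\sW^\alpha$.
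\end{proof}

\section{Whittaker functions and Bessel distributions}\label{sec:general}

\subsection{Truncated integrals}

For $d\in\R$, let $\cW_d$ be the Fr\'echet space of smooth functions $W$ on $G$ such that
\[
W(\bar ng)=\eta'(\bar n)W(g),\qquad\sup_g e^{-d|H(g)|}\,|R_uW(g)|<\infty\quad(u\in U(\lie g)).
\]
It is a smooth representation of moderate growth under $R$. Put $\cW=\bigcup_d\cW_d$ and $\cS=\bigcap_d\cW_d$. Let $\lie n_\eta\subset U(\lie n)$ be the span of the elements $X-\eta(X)$, $X\in\lie n$.

Fix $\phi\in C_c^\infty(N)$ with $\phi(1)=1$, and put $\phi_T(n)=\phi(a_T^{-1}na_T)$. Define
\[
\Av_TW(g)=\int_N\phi_T(n)\,\eta(n)^{-1}\,W(gn)\,dn\qquad(T\ge1).
\]

\begin{lemma}\label{lem:parts}
For each $d$ there is $k$ such that, for all $W\in\lie n_\eta^k\cW_d$, $\Av_TW$ tends to zero locally uniformly as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $W=(X_1-\eta(X_1))\cdots(X_k-\eta(X_k))W_1$. Integration by parts gives
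\[
\Av_TW(g)=(-1)^k\int_N(X_k\cdots X_1\phi_T)(n)\,\eta(n)^{-1}W_1(gn)\,dn .
\]
The eigenvalues of $\mathrm{ad}\,h$ on $\lie n$ are at least $1$, so $X_k\cdots X_1\phi_T=O(T^{-k})$. The support of $\phi_T$ has volume $O(T^q)$. On it, $W_1(gn)=O(T^b)$ locally uniformly in $g$, with $b$ depending only on $d$. Take $k>b+q$.
\end{proof}

\subsection{Results on Whittaker functionals}

A Casselman--Wallach representation is a smooth Fr\'echet representation of moderate growth whose $K$-finite vectors form an admissible module of finite length. We use their standard properties (\cite[Chapter 11]{W}). The smooth contragredient of $V$ is denoted by $\tilde V$.

For a finite dimensional smooth representation $\sigma$ of $\bar P$, let $I(\sigma)$ be the space of smooth functions $\varphi$ on $G$ with $\varphi(\bar pg)=\sigma(\bar p)\varphi(g)$. By Casselman's subrepresentation theorem, every Casselman--Wallach representation embeds in some $I(\sigma)$. Let $I^0(\sigma)$ consist of the functions which vanish with all derivatives outside $\Omega$. Restriction identifies it with the space of $\sigma$-valued Schwartz functions on $N$.

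\begin{theorem}[\cite{CHM}]\label{thm:CHM}
Let $\eta$ be a non-degenerate unitary character of $N$.
\begin{enumerate}
\item $I(\sigma)=I^0(\sigma)+\lie n_\eta I(\sigma)$.
\item If $V$ is a Casselman--Wallach representation, $\lie n_\eta V$ is closed and of finite codimension. The functor $V\mapsto V/\lie n_\eta V$ is exact.
\end{enumerate}
\end{theorem}

We also need the continuation of the Jacquet integral, which goes back to Jacquet and Schiffmann.

\begin{theorem}[{\cite[\S15.4]{W}}]\label{thm:Jacquet}
For $\varphi\in C^\infty(M\backslash K)$ put $\varphi_s(\bar nak)=\Psi(a)^{1+s}\varphi(k)$. The integral
\[
\lambda_s(\varphi_s)=\int_N\varphi_s(n)\,\eta(n)^{-1}\,dn\qquad(\mathrm{Re}\,s>0)
\]
extends to an entire family of continuous functionals on $C^\infty(M\backslash K)$.
\end{theorem}

\subsection{Realization of Bessel distributions}

\begin{definition}
A \emph{Bessel distribution} on $G$ is a distribution of moderate growth which satisfies \eqref{eq:equiv} and is annihilated by an ideal of finite codimension in the center $Z(\lie g)$ of $U(\lie g)$.
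\end{definition}

\begin{proposition}\label{prop:limit}
For each Bessel distribution $J$ there is $W\in\cW$ such that $\Av_TW\to J$ in the sense of distributions.
\end{proposition}

\begin{proof}
\textbf{Step 1.}
Since $J$ has moderate growth, there is $d$ such that $f\mapsto R(f)J$ maps $C_c^\infty(G)$ continuously into $\cW_d$. The image lies in the closed subspace $V$ annihilated by the annihilator of $J$ in $Z(\lie g)$. The $K$-finite elements of $V$ are real analytic. Also $U(\lie g)=U(\bar{\lie n})EZ(\lie g)U(\lie k)$ for a finite dimensional space $E$ (\cite[\S3.7]{W}). Hence $V$ is admissible. Being $Z(\lie g)$-finite, it is a Casselman--Wallach representation.

Let $f_j$ be an approximate identity. By the Dixmier--Malliavin theorem, $\tilde V$ is spanned by the vectors $\tilde v\circ R(f)$ with $\tilde v\in\tilde V$ and $f\in C_c^\infty(G)$. The value of such a vector at $R(f_j)J$ tends to $\tilde v(R(f)J)$. By the Banach--Steinhaus theorem, $R(f_j)J$ therefore converges weakly to a continuous functional $\lambda$ on $\tilde V$. By \eqref{eq:equiv}, $\lambda$ vanishes on $\lie n_{\eta^{-1}}\tilde V$. For $f\in C_c^\infty(G)$, the functional $\tilde v_f(v)=\int_Gfv$ belongs to $\tilde V$, and $\lambda(\tilde v_f)=J(f)$. So it suffices to find $W\in V$ such that $\Av_TW\to\lambda$ weakly.

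\textbf{Step 2.}
Embed $\tilde V$ in some $I(\sigma)$. By Theorem~\ref{thm:CHM}(2), $\lambda$ extends to a continuous functional on $I(\sigma)$ which vanishes on $\lie n_{\eta^{-1}}I(\sigma)$. On $I^0(\sigma)$ it is then of the form $\int_N\eta(n)\,\ell(\varphi(n))\,dn$ with $\ell\in\sigma^*$. Choose $\kappa\in C_c^\infty(N)$ of integral $1$, and put
\[
v(\varphi)=\int_N\kappa(n)\,\eta(n)\,\ell(\varphi(n))\,dn .
\]
This is a smooth vector of the contragredient of $I(\sigma)$, so its restriction to $\tilde V$ is an element $W\in V$. It remains to show that
\[
\int_N\phi_T(n)\,\eta(n)^{-1}\,v(R(n^{-1})\varphi)\,dn\longrightarrow\lambda(\varphi)\qquad(\varphi\in I(\sigma)).
\]
For $\varphi\in I^0(\sigma)$ this follows by dominated convergence. For $\varphi\in\lie n_{\eta^{-1}}^kI(\sigma)$ the right side is zero. The left side tends to zero for large $k$, by the calculation of Lemma~\ref{lem:parts} with right invariant vector fields, because all matrix coefficients of $I(\sigma)$ are $O(\|n\|^b)$ with one exponent $b$. Iteration of Theorem~\ref{thm:CHM}(1) shows that these two subspaces span $I(\sigma)$.
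\end{proof}

\section{Radial part of the action of $\lie n$}\label{sec:radial}

\subsection{Differential operators in Iwasawa coordinates}

We regard $W\in\cW_d$ as a function on $A\times K$, and put $y_\alpha=a^{-\alpha}$ for $\alpha\in\Pi$. For $Y\in\lier g$ let
\[
\partial_YW(a,k)=\frac{d}{dt}\Big|_{t=0}W(a\exp(tY)k)=(R_{\Ad(k^{-1})Y}W)(ak).
\]
This is a derivative in $a$ if $Y\in\lier a$, and a derivative in $k$ if $Y\in\lier k$. If $Y\in\bar{\lie n}_0$, it is multiplication by $\sum_\alpha y_\alpha\eta'(Y_{-\alpha})$, where $Y_{-\alpha}$ is the component of $Y$ in the root space of $-\alpha$.

Let $\cD$ be the algebra generated by the polynomial functions on $K$, the $y_\alpha$, and the $\partial_Y$ with $Y\in\lier a+\lier k$. Since $\eta'$ is non-degenerate, $\cD$ is also generated by the polynomial functions on $K$ and the $R_X$. Hence it acts continuously on $\cW_d$. In particular, multiplication by a polynomial in $y$ preserves $\cW_d$.

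Decomposing $\Ad(k)X$ along $\bar{\lie n}_0\oplus(\lier a+\lier k)$, we get
\[
R_X=V_X+c_X,\qquad c_X(k,y)=\sum_{\alpha\in\Pi}y_\alpha\,\eta'\bigl((\Ad(k)X)_{-\alpha}\bigr)\qquad(X\in\lier g).
\]
Here $c_X$ is purely imaginary, and $V_X$ is a combination of the $\partial_Y$, $Y\in\lier a+\lier k$, with real coefficients depending on $k$.

The coefficients of our operators will be functions on $\cY=K\times\R^\Pi$, pulled back by $(a,k)\mapsto(k,y)$. On such functions, $Y\in\lier a$ acts as $-\sum\alpha(Y)y_\alpha\,\partial/\partial y_\alpha$. Put
\[
Z_{w,\alpha}=C_w\times\{y_\alpha=0\},\qquad Z=\bigcup_{\alpha\in\Pi}\ \bigcup_{w\in\sW^\alpha}Z_{w,\alpha}.
\]
The set $Z$ is closed by \eqref{eq:zeros}, and it does not meet the image of $A\times K$. The $K$-components of the $V_X$ generate the right action of $G$ on $K=\bar NA\backslash G$. Therefore $V_X$ is tangent to every $Z_{w,\alpha}$ when $X\in\lier n$.

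\begin{lemma}\label{lem:X}
Let $w\in\sW^\alpha$. There is a Nash map $X:C_w\to\lier n$ with the following properties at each point $z=(k,y)$ of $Z_{w,\alpha}$.
\begin{enumerate}
\item $\Ad(k)X(k)\in\bar{\lie n}_0$, $\ c_{X(k)}(z)=0$ and $\eta(X(k))=\I$.
\item The vector field $V_{X(k)}$ on $\cY$ vanishes at $z$, and its linear part there is nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\gamma$ as in Lemma~\ref{lem:weyl}, and a real root vector $E$ for $\gamma$ with $\eta(E)=\I$. Write $k=\bar pwn$ with $\bar p\in\bar P$ and $n\in N\cap w^{-1}Nw$, and put $X(k)=\Ad(n^{-1})E$. Then $\Ad(k)X(k)=\Ad(\bar pw)E$ lies in $\lie g_{w\gamma}+[\bar{\lie n},\bar{\lie n}]$. Its component for $-\beta$ is thus zero for each simple root $\beta\ne\alpha$. Since $y_\alpha=0$, (1) follows.

By (1), the coefficients of $V_{X(k)}$ vanish at $k$. The linear part of its $K$-component is, up to sign and conjugation, the action of an element of $\bar{\lie n}_0$ on $\lier g/(\bar{\lie n}_0+\lier a)$. This is nilpotent. Each $V_{X(k)}y_\beta$ is $y_\beta$ times a function on $K$ vanishing at $k$, so the linear part maps $dy_\beta$ into $T_k^*K$. This proves (2).
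\end{proof}

\subsection{Reduction to rapidly decreasing functions}

For a closed semi-algebraic subset $Z'\subset Z$, put $r_{Z'}=\min\{1,\dist(\cdot,Z')\}$, with $r_\emptyset=1$. Let $\cW_d(Z')\subset\cW_d$ be the Fr\'echet space defined by the seminorms
\[
\sup\ r_{Z'}^{-m}\,e^{-d|\log a|}\,|DW|\qquad(D\in\cD,\ m\ge0).
\]
It is stable under $\cD$, and hence under $U(\lie g)$.

\begin{lemma}\label{lem:decay}
Given $B$, $m$ and $u\in U(\lie g)$, there is a continuous seminorm $\nu$ on $\cW_d(Z)$ such that
\[
|R_uW(g)|\le\nu(W)\,e^{-m|H(g)|}\qquad(g\in G_B).
\]
\end{lemma}

\begin{proof}
Let $ak\in G_B$. The function $a^{-\mu_\alpha}$ is a monomial in $y$ divisible by $y_\alpha$, so
\begin{equation}\label{eq:minor}
|\Delta_\alpha(k)|\le B\,a^{-\mu_\alpha}\le B\,y_\alpha(1+|y|)^b .
\end{equation}
By \eqref{eq:zeros} and the {\L}ojasiewicz inequality, there is $0<c\le1$ such that $r_Z\le Cy_\alpha^c(1+|y|)^b$ for every $\alpha$. Thus all the $y_\alpha^{\pm1}$ are bounded by a constant times a power of $(1+|y|)/r_Z$. Since $H_G(a)$ is bounded, the same holds for $e^{|\log a|}$. The lemma follows.
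\end{proof}

\begin{proposition}\label{prop:reduction}
Let $\{X_i\}$ be a basis of $\lier n$. Each $W\in\cW_d$ can be written as
\[
W=W_0+\sum_i(X_i-\eta(X_i))W_i,\qquad W_0\in\cW_d(Z),\quad W_i\in\cW_d .
\]
One can arrange that $W_0$ and the $W_i$ are supported in the support of $W$, and that $W_0$ stays bounded in $\cW_d(Z)$ as $W$ runs over a given bounded set.
\end{proposition}

\begin{proof}
We adjoin the sets $Z_{w,\alpha}$ one at a time, in order of increasing $\dim C_w$. By \eqref{eq:zeros}, each partial union is closed. Let $Z'$ and $Z''=Z'\cup Z_{w,\alpha}$ be two consecutive unions. It suffices to prove the statement with $\cW_d(Z')$ and $\cW_d(Z'')$ in place of $\cW_d$ and $\cW_d(Z)$.

The set $\Sigma=Z''\setminus Z'$ is a closed Nash submanifold of $\cY\setminus Z'$. Call a smooth function on $\cY\setminus Z'$ \emph{tempered} if each of its derivatives is bounded by a constant times a power of $(1+|y|)/r_{Z'}$. Multiplication by such a function preserves $\cW_d(Z')$. Every tempered function on $\Sigma$, and in particular every Nash function, is the restriction of one on $\cY\setminus Z'$ (\cite[\S4.6]{AG}). Let $\cI_m$ be the space of tempered functions vanishing to order $m$ on $\Sigma$.

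\textbf{Step 1.}
Write the map of Lemma~\ref{lem:X} as $\sum f_iX_i$ on $\Sigma$, and extend the $f_i$ to real tempered functions. Consider the operator
\[
\Theta=\sum_i(R_{X_i}-\eta(X_i))\circ f_i=\sum_if_iV_{X_i}+c,
\]
where
\[
c=\sum_if_i\,(c_{X_i}-\eta(X_i))+\sum_iV_{X_i}(f_i).
\]
By Lemma~\ref{lem:X}(1), the coefficients of $\sum f_iV_{X_i}$ lie in $\cI_1$. On $\Sigma$, the first sum in $c$ equals $-\I$ and the second is real, so $|c|\ge1$. Choose a tempered $c'$ with $cc'=1$ on $\Sigma$. Then
\[
\Theta\circ c'=1-\Lambda,
\]
where $\Lambda$ is a first order operator with all its coefficients in $\cI_1$.

\textbf{Step 2.}
Let $V=-c'\sum f_iV_{X_i}$ be the vector field part of $\Lambda$. It preserves each $\cI_m$. If $f\in\cI_1$, then $V_{X_i}f\in\cI_1$, because $V_{X_i}$ is tangent to $\Sigma$. Hence, at a point $z=(k,y)$ of $\Sigma$,
\[
d(Vf)_z=-c'(z)\,d(V_{X(k)}f)_z .
\]
By Lemma~\ref{lem:X}(2), $V$ induces a nilpotent endomorphism of the conormal bundle of $\Sigma$. The space $\cI_m/\cI_{m+1}$ consists of sections of the $m$-th symmetric power of this bundle, so $V$ is nilpotent on it. For $f\in\cI_m$ and $D\in\cD$ we have
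\[
\Lambda\circ fD\equiv(Vf)D\pmod{\cI_{m+1}\cD}.
\]
It follows that, for each $m$, $\Lambda^j\in\cI_m\cD$ for all large $j$.

If $f\in\cI_m$, then $|f|\le Cr_{Z''}^m\bigl((1+|y|)/r_{Z'}\bigr)^b$. This is clear where $r_{Z''}\ge r_{Z'}/2$, and elsewhere it follows from Taylor's formula at a nearest point of $\Sigma$. Therefore, given $D\in\cD$ and $m$, we have for all large $j$
\begin{equation}\label{eq:gain}
|D\Lambda^jW|\le\nu_j(W)\,r_{Z''}^m\,e^{d|\log a|}\qquad(W\in\cW_d(Z')),
\end{equation}
where $\nu_j$ is a continuous seminorm.

\textbf{Step 3.}
We sum the series $\sum\Lambda^jW$ by Borel's method. Let $\theta_\epsilon$ be a smooth function on $\cY$ which is $1$ where $r_{Z''}\le\epsilon/2$, is $0$ where $r_{Z''}\ge\epsilon$, and has derivatives of order $m$ of size $O(\epsilon^{-m})$. Let $\|\cdot\|_n$ be an increasing sequence of seminorms, of the above form, defining $\cW_d(Z'')$.

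By \eqref{eq:gain} there is $j(n)\ge n$ such that, for $j\ge j(n)$, $\|\Lambda^jW\|_n$ is finite and $\|\theta_\epsilon\Lambda^jW\|_n\to0$ as $\epsilon\to0$. This holds uniformly for $W$ in the given bounded set. Choose $\epsilon_j$ so that $\|\theta_{\epsilon_j}\Lambda^jW\|_n\le2^{-j}$ whenever $j\ge j(n)$. As $r_{Z''}\le r_{Z'}$, the series
\[
W'=\sum_{j\ge0}\theta_{\epsilon_j}\Lambda^jW
\]
converges in $\cW_d(Z')$. Multiplication by $1-\theta_\epsilon$ maps $\cW_d$ into $\cW_d(Z'')$. Hence $\|W'-\sum_{j<l}\Lambda^jW\|_n$ is finite, and bounded in $W$, for each $l\ge j(n)$. Now
\[
W-(1-\Lambda)W'=\Lambda^lW-(1-\Lambda)\Bigl(W'-\sum_{j<l}\Lambda^jW\Bigr)
\]
for every $l$. Taking $l$ large, we see that each seminorm $\|\cdot\|_n$ of the left side is finite and bounded in $W$. Put $W_0=W-(1-\Lambda)W'$ and $W_i=f_ic'W'$. None of these operations enlarges the support.
\end{proof}

By iterating the proposition we obtain
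\begin{equation}\label{eq:iterate}
\cW_d=\cW_d(Z)+\lie n_\eta^k\,\cW_d\qquad(k\ge1).
\end{equation}

\section{Regularity of Bessel distributions}\label{sec:regularity}

If $W\in\cW_d(Z)$, then \eqref{eq:GK}, \eqref{eq:tau} and Lemma~\ref{lem:decay} give $|\Av_TW|\le C\tau^{1+s}$ on $G_B\cap\Omega$ for each $s>0$. In view of Lemma~\ref{lem:tau}, we need an exponent less than one.

\subsection{Integrals over the level sets of $\xi$}

Put $F_s=(\Psi^{1+s}|_N)^\natural$.

\begin{lemma}\label{lem:level}
There is $0<\eps<1/2$ such that $F_{-\eps}\in L^2(\R)$.
\end{lemma}

\begin{proof}
For $\mathrm{Re}\,s>0$ the function $F_s$ is integrable. Its Fourier transform is
\[
\hat F_s(t)=\int_N\Psi(n)^{1+s}e^{-\I t\xi(n)}\,dn=t^{(s-1)q/2}\,\lambda_s\bigl(R(a_t)\Psi^{1+s}\bigr)\qquad(t>0).
\]
The same formula for $\eta^{-1}$ covers $t<0$. By Theorem~\ref{thm:Jacquet}, $\hat F_s(t)$ is entire in $s$ for $t\ne0$.

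The $\lambda_s$ with $|s-1|\le2$ are equicontinuous. For these $s$ it follows that $\lambda_s(R(a_t)R_u\Psi^{1+s})=O(t^b+t^{-b})$, with $b$ independent of $u\in U(\lie g)$. If $E$ is a simple root vector, replacing $u$ by $Eu$ multiplies this expression by $t\,\eta(E)$. Hence, uniformly for $|s-1|\le2$,
\[
|\hat F_s(t)|\le C|t|^{-1}\quad(|t|\ge1),\qquad|\hat F_s(t)|\le C|t|^{-b}\quad(0<|t|\le1).
\]
Let $s_0>0$ be small. By \eqref{eq:GK}, $\hat F_s(t)$ is bounded for $|s-1|\le1-s_0$. The three circles theorem gives
\[
|\hat F_s(t)|\le C|t|^{-b\vartheta}\qquad(0<|t|\le1,\ |s-1|\le1+s_0),
\]
where $\vartheta=\log\frac{1+s_0}{1-s_0}\big/\log\frac{2}{1-s_0}$. Fix $s_0<1/2$ so small that $b\vartheta<1/2$. Then $\int_\R\hat F_s(t)\hat F_s(-t)\,dt$ is holomorphic on the disc $|s-1|<1+s_0$. For real $0<s<2$, Plancherel's theorem shows that it is $2\pi$ times
\[
\int_\R F_s(x)^2\,dx=\int_{\xi(n_1)=\xi(n_2)}\bigl(\Psi(n_1)\Psi(n_2)\bigr)^{1+s}.
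\]
As $\Psi\le1$ on $N$, this is the Laplace transform of a positive measure on $[0,\infty)$. By Landau's theorem its abscissa of convergence, if finite, is a singular point. So it converges for $s>-s_0$.
\end{proof}

\subsection{The regularity theorem}

\begin{proposition}\label{prop:L2}
Let $W\in\cW_d(Z)$ and $B>0$. There is $C$ such that
\[
\int_1^2|\Av_TW(ga_t^{-1})|^2\,dt\le C\,\tau(g)^{2-2\eps}\qquad(g\in G_B\cap\Omega,\ T\ge1).
\]
\end{proposition}

\begin{proof}
For $1\le r\le2$ and $t\in\R$ put
\[
u(r,n)=r^q\,\phi_{T/r}(n)\,W(gna_r^{-1}),\qquad\hat u(r,t)=\int_Nu(r,n)\,e^{-\I t\xi(n)}\,dn .
\]
The substitution $n\mapsto a_tna_t^{-1}$ shows that $\Av_TW(ga_t^{-1})=\hat u(t,t)$.

The functions $\phi_{T/r}$ and $\partial_r\phi_{T/r}$ are bounded uniformly in $T$, and the points $gna_r^{-1}$ lie in a fixed $G_{B'}$. Write $g=\bar nln_0$. Lemma~\ref{lem:decay} and \eqref{eq:tau} give
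\[
|u|+|\partial_ru|\le C\,\Psi(gn)^{1-\eps}=C\,\tau(g)^{1-\eps}\,\Psi(n_0n)^{1-\eps}.
\]
Integrate over $\xi^{-1}(x)$ and apply Plancherel's theorem in $x$. For each $r$ we obtain
\[
\int_\R\bigl(|\hat u(r,t)|^2+|\partial_r\hat u(r,t)|^2\bigr)\,dt\le C\,\tau(g)^{2-2\eps}\,\|F_{-\eps}\|_{L^2}^2 .
\]
It remains to integrate over $t\in[1,2]$ the Sobolev inequality
\[
|\hat u(t,t)|^2\le C\int_1^2\bigl(|\hat u(r,t)|^2+|\partial_r\hat u(r,t)|^2\bigr)\,dr. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:regularity}
Let $\eps$ be as in Lemma~\ref{lem:level}, and $0<\delta<\eps/(1-\eps)$. Every Bessel distribution $J$ is a function in $L^{1+\delta}_{\mathrm{loc}}(G)$ which is real analytic on $\Omega$. For each $B$ there is $C$ such that
\begin{equation}\label{eq:bound}
\int_1^2|J(ga_t^{-1})|^2\,dt\le C\,\tau(g)^{2-2\eps}\qquad(g\in G_B\cap\Omega).
\end{equation}
\end{theorem}

\begin{proof}
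By Proposition~\ref{prop:limit}, $J=\lim\Av_TW$ for some $W\in\cW_d$. By \eqref{eq:iterate} and Lemma~\ref{lem:parts}, we may assume $W\in\cW_d(Z)$. Let $\omega\subset G$ be compact, and put $\omega'=\bigcup_{1\le t\le2}\omega a_t$. As $\delta<1$, H\"older's inequality and Proposition~\ref{prop:L2} give
\[
\int_\omega|\Av_TW|^{1+\delta}\le\int_{\omega'}\int_1^2|\Av_TW(ga_t^{-1})|^{1+\delta}\,dt\,dg\le C\int_{\omega'}\tau^{(1-\eps)(1+\delta)} .
\]
The last integral is finite by Lemma~\ref{lem:tau}. So the $\Av_TW$ are bounded in the reflexive space $L^{1+\delta}(\omega)$ for every $\omega$, and their limit $J$ belongs to $L^{1+\delta}_{\mathrm{loc}}(G)$.

Identify cotangent vectors with elements of $\lier g$ by an invariant form. By \eqref{eq:equiv}, a covector in the analytic wave front set of $J$ at $l\in L$ is orthogonal to $\lier n+\bar{\lie n}_0$, so it lies in $\lier l$. It is nilpotent because $J$ is $Z(\lie g)$-finite. Every element of $\lier l$ is semisimple, so the covector is zero. Thus $J$ is analytic near $L$, and hence on $\Omega$.

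Finally, $\Av_TW$ converges locally uniformly on $\Omega$, by Lemma~\ref{lem:decay} and \eqref{eq:GK}. Therefore \eqref{eq:bound} follows from Proposition~\ref{prop:L2}.
\end{proof}

\begin{remark}
For $SL(2,\R)$ one has $F_{-\eps}(x)\asymp(1+x^2)^{-(1-\eps)/2}$, so every $\eps<1/2$ is allowed. This agrees with the decay $x^{-1/2}$ of the classical Bessel functions. We have not determined the best value of $\delta$ for general $G$.
\end{remark}

\section{Kloosterman integrals}\label{sec:Kloosterman}

\subsection{Kernel functions on the relevant cells}

For $g\in Lw$ relevant and $\phi\in C_c^\infty(N_w\backslash N)$ with $\phi(1)=1$, put
\begin{equation}\label{eq:O}
O_g(W)=\lim_{T\to\infty}\int_{N_w\backslash N}\phi(a_T^{-1}na_T)\,\eta(n)^{-1}\,W(gn)\,dn .
\end{equation}

\begin{theorem}\label{thm:kernel}
\begin{enumerate}
\item The limit \eqref{eq:O} exists for every $W\in\cW$ and is independent of $\phi$. It is continuous on each $\cW_d$, and $O_g(R(n)W)=\eta(n)O_g(W)$. On $\cS$ it is given by the absolutely convergent integral without cutoff.
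\item Suppose that $G$ is quasi-split and $\eta(n)=\eta'(w_0nw_0^{-1})$. For each irreducible generic $\pi$ there is a scalar $j_\pi(g)$ such that $O_g(W)=j_\pi(g)W(w_0)$ on the Whittaker model of $\pi$. If $W=\int W_\pi\,d\mu(\pi)$ converges absolutely in some $\cW_d$, with $W_\pi$ in the model of $\pi$, then
\[
O_g(W)=\int j_\pi(g)\,W_\pi(w_0)\,d\mu(\pi).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Write $g=lw$ and identify $N_w\backslash N$ with $N\cap w^{-1}Nw$. On this group, $\Psi(gn)=\Psi(l)\Psi(wnw^{-1})$. By \eqref{eq:GK} and Lemma~\ref{lem:decay}, the integral without cutoff converges absolutely for $W\in\cS$ and for $W\in\cW_d(Z)$. In these cases it equals the limit, and it vanishes on $\lie n_\eta\cW_d(Z)$.

The group $N_w$ is normalized by the $a_t$, so the proof of Lemma~\ref{lem:parts} applies on $N_w\backslash N$. It shows that the limit is zero on $\lie n_\eta^k\cW_d$ for large $k$. By \eqref{eq:iterate}, the limit exists on $\cW_d$, is independent of $\phi$, and vanishes on $\lie n_\eta\cW_d$. It is continuous by the Banach--Steinhaus theorem, and therefore $N$-equivariant.

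(2) Both $O_g$ and $W\mapsto W(w_0)$ are continuous $\eta$-equivariant functionals on $\pi$, and the second is non-zero. They are proportional by the uniqueness of such functionals (\cite{Sh}, \cite{CHM}). The last formula follows from the continuity of $O_g$.
\end{proof}

\subsection{Density of the regular integrals}

By a \emph{cutoff} we now mean a function $\chi=\chi_0\circ\Delta$, where $\chi_0$ is smooth with compact support. It is $\bar N\times N$-invariant, and each $R_u\chi$ is bounded by a constant times a power of $e^{|H(g)|}$. By Lemma~\ref{lem:decay}, multiplication by $\chi$ maps $\cW_d(Z)$ continuously into $\cS$.

\begin{lemma}\label{lem:extend}
Let $S$ be a continuous $\eta$-equivariant functional on $\cS$, and $\chi$ a cutoff. Then $W\mapsto S(\chi W)$ extends to an $\eta$-equivariant functional on $\cW$ which is continuous on each $\cW_d$.
\end{lemma}

\begin{proof}
Let $\cW_c$ be the subspace of functions with compact support modulo $\bar N$. If $W\in\cW_c$, the functions $W_0,W_i$ of Proposition~\ref{prop:reduction} lie in $\cW_c$, so $S(\chi W)=S(\chi W_0)$. This stays bounded when $W$ is bounded in $\cW_d$. Hence the functional is continuous on $\cW_c$ for the topology of every $\cW_d$. Since $\cW_c$ is dense in $\cW_d$ for the topology of $\cW_{d+1}$, the lemma follows.
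\end{proof}

Let $\Xi$ be Harish-Chandra's spherical function. Let $\cC$ be the Fr\'echet space of smooth functions on $G$ all of whose two-sided derivatives are $O(\Xi)$. The next lemma follows \cite[\S6.3]{SV} and \cite{BP}.

\begin{lemma}\label{lem:C}
The map $\cS(G)\to\cS$ given by
\[
W_f(g)=\int_{\bar N}f(\bar ng)\,\eta'(\bar n)^{-1}\,d\bar n
\]
extends to a continuous map $\cC\to\cW_d$, for some $d$, with the same equivariance under left translation by $\bar N$ and right translation by $G$.
\end{lemma}

\begin{proof}
For $n\in N$ we have $\Xi(n)=C\int_N\Psi(n'n)\Psi(n')\,dn'$. So $(\Xi|_N)^\natural$ is a multiple of the convolution of $F_0(x)$ with $F_0(-x)$. Since $F_0\le F_{-\eps}^{1/2}F_\eps^{1/2}\in L^{4/3}$, Young's inequality gives $(\Xi|_N)^\natural\in L^2$. By symmetry the same holds for $(\bar N,\eta')$. Thus $f\mapsto(f|_{\bar N})^\natural$ is continuous from $\cC$ to $L^2(\R)$.

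Conjugation by the $a_t$ acts smoothly on $\cC$, and it acts on $(f|_{\bar N})^\natural$ by dilation, up to a power of $t$. Hence the Fourier transform of $(f|_{\bar N})^\natural$ has a locally square integrable derivative away from $0$. Its value $\ell(f)$ at $1$ is therefore a continuous functional on $\cC$. It is equivariant for left translation by $\bar N$. Put $W_f(g)=\ell(R(g)f)$.
\end{proof}

\begin{theorem}\label{thm:density}
For $f\in\cS(G)$ the following are equivalent.
\begin{enumerate}
\item $\Kl(f;l)=0$ for all $l\in L$.
\item The Bessel distributions of all irreducible tempered representations vanish at $f$.
\item Every distribution of moderate growth satisfying \eqref{eq:equiv} vanishes at $f$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (1). If $\chi_0=1$ near $0$, then $\chi_0(\Delta/B)f\to f$ in $\cS(G)$ as $B\to\infty$. For the other implications it is thus enough to prove vanishing at $\chi f$ for every cutoff $\chi$.

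Assume (1), and let $J$ be a Bessel distribution. By \eqref{eq:bound} and Lemma~\ref{lem:tau}, the function $\chi J\|g\|^{-b}$ is integrable for large $b$. So the formula $J(\chi f)=\int_\Omega J\chi f$, valid on $C_c^\infty(G)$ by Theorem~\ref{thm:regularity}, holds on $\cS(G)$. Fubini's theorem gives
\[
J(\chi f)=C\int_LJ(l)\,\chi(l)\,\Kl(f;l)\,\Psi(l)^{-2}\,dl=0 .
\]

To deduce (3) from (2), it is convenient to replace $(\eta',\eta)$ by their inverses in the statement. By the Iwasawa decomposition, a distribution as in (3) is then of the form $f\mapsto S(W_f)$, with $S$ as in Lemma~\ref{lem:extend}. Let $S_\chi$ be the extension given by that lemma. Harish-Chandra's Plancherel formula reads
\[
f=\int f_\pi\,d\mu(\pi),\qquad f_\pi(g)=\mathrm{tr}\bigl(\pi(g)^{-1}\pi(f)\bigr),
\]
where $\pi$ runs over the tempered dual. The integral converges absolutely in $\cC$ (\cite[Chapter 13]{W}, \cite[Chapter 2]{BP}). By Lemma~\ref{lem:C},
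\[
S(W_{\chi f})=S_\chi(W_f)=\int S_\chi(W_{f_\pi})\,d\mu(\pi).
\]
On matrix coefficients $c(g)=\langle\pi(g)^{-1}v,\tilde v\rangle$, the expression $S_\chi(W_c)$ is a continuous bilinear form, equivariant under $\bar N$ in $v$ and under $N$ in $\tilde v$. By Theorem~\ref{thm:CHM}(2) it is a finite sum of products of continuous Whittaker functionals. Hence $f\mapsto S_\chi(W_{f_\pi})$ is a finite sum of Bessel distributions of $\pi$, and the integrand vanishes by (2).
\end{proof}

\section{The $p$-adic case}\label{sec:padic}

Let $G$ be a quasi-split reductive group over a finite extension $F$ of $\mathbb{Q}_p$, with $N\ne\{1\}$. Let $K$ be a special maximal compact subgroup in good position, so that $G=\bar PK$. We define $H$, $\Psi$, $\tau$, $\Delta_\alpha$ and $G_B$ as before, and put $y_\alpha=e^{-\alpha(H(g))}$. Then \eqref{eq:GK}--\eqref{eq:zeros}, \eqref{eq:minor} and the lemmas of \S\ref{sec:group} remain valid.

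Write $\eta=\psi\circ\xi$ and $\eta'=\psi\circ\xi'$, where $\psi$ is a character of $F$ and $\xi,\xi'$ are algebraic homomorphisms to $F$. For $t\in F^\times$, let $a_t$ be the value at $t$ of the sum of the absolute positive coroots. Then $\xi(a_tna_t^{-1})=t^2\xi(n)$.

Let $\cW$ be the space of left $\eta'$-equivariant functions on $G$ which are right invariant under an open subgroup. Exhaust $N$ by an increasing sequence of compact open subgroups $N_j$ normalized by the $a_t$ with $|t|=1$. Put $\Av_jW(g)=\int_{N_j}\eta(n)^{-1}W(gn)\,dn$.

For split groups, the next lemma is essentially the main result of \cite{LM1}.

\begin{lemma}\label{lem:stable}
For $W\in\cW$ there is $j$ such that the support of $\Av_jW$ meets each $G_B$ in a set which is compact modulo $\bar N$.
\end{lemma}

\begin{proof}
Let $\cY$ be the homogeneous vector bundle over $\bar P\backslash G$ whose fiber is the space of algebraic homomorphisms $\zeta=(\zeta_\alpha)_{\alpha\in\Pi}:\bar N\to F$. Map $g\in G$ to the class of $(\xi',g)$. If $W(lk)\ne0$, the character $\bar n\mapsto\eta'(l\bar nl^{-1})$ is trivial on a fixed open subgroup of $\bar N$. So the support of $W$ has relatively compact image, and $\cW$ is the space of compactly supported sections of a $G$-equivariant sheaf on $\cY$. An element $u\in g^{-1}\bar Ng$ fixes the class of $(\zeta,g)$, and acts on its stalk by $\psi(\zeta(gug^{-1}))$.

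Let $Z\subset\cY$ be the closed $N$-stable set where $\zeta_\alpha=0$ and $\Delta_\alpha(g)=0$ for some $\alpha$. At a point of $Z$, write $g=\bar pwn$. Take $\gamma$ as in Lemma~\ref{lem:weyl}, and a root vector $E$ for $\gamma$ with $\eta(\exp E)\ne1$. As in Lemma~\ref{lem:X}, the element $u=n^{-1}\exp(E)\,n$ fixes the point and acts trivially on its stalk, while $\eta(u)\ne1$. By \cite[Theorems 6.9, 6.15]{BZ}, the sections over $Z$ have no $(N,\eta)$-coinvariants. Hence some $\Av_jW$ vanishes near $Z$.

On the support of this function $y$ is bounded, and $y_\alpha+|\Delta_\alpha(k)|$ is bounded away from zero for each $\alpha$. By \eqref{eq:minor}, each $y_\alpha$ is bounded away from zero on the part of the support in $G_B$. So $H(g)$ is bounded there.
\end{proof}

\begin{lemma}\label{lem:levelp}
There is $0<\eps<1/2$ such that $(\Psi^{1-\eps}|_N)^\natural\in L^2(F)$.
\end{lemma}

\begin{proof}
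The Jacquet integral $\lambda_s$ is entire by \cite[\S2]{CS}. Since $F^\times$ has finitely many square classes, the proof of Lemma~\ref{lem:level} applies once we bound $\lambda_s(R(a_\varpi^m)\Psi^{1+s})$ for $m\in\mathbb Z$, where $\varpi$ is a uniformizer. This expression vanishes for $m$ below a bound independent of $s$.

Let $K_0\subset K$ be a small open subgroup with an Iwahori factorization, and let $e$ be the projection onto the $K_0$-fixed vectors. For $m\ge0$, the vector $(eR(a_\varpi)e)^m\Psi^{1+s}$ is the average of $R(a_\varpi^m)\Psi^{1+s}$ over $N\cap K_0$. So $\lambda_s$ takes the same value on both. The operator $eR(a_\varpi)e$ is a finite matrix depending holomorphically on $s$. Hence this value is $O(C^m)$ uniformly for $|s-1|\le2$, which is the required bound.
\end{proof}

\begin{theorem}\label{thm:padic}
There is $\delta>0$ such that the Bessel distribution of every irreducible generic representation of $G$ is a function in $L^{1+\delta}_{\mathrm{loc}}(G)$.
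\end{theorem}

\begin{proof}
Let $J(g)=\langle\lambda',\pi(g)\lambda\rangle$ be non-zero. By \cite[\S2]{LM2}, the integrals
\[
\int_{N_j}\eta(n)^{-1}\langle\pi(n)v,\tilde v\rangle\,dn
\]
are independent of $j$ for large $j$, and define a non-zero bilinear form. By the uniqueness of Whittaker functionals, we can choose $v$ so that this form equals $\lambda(\tilde v)$. Then $J=\lim\Av_jW$ for $W(g)=\langle\lambda',\pi(g)v\rangle$.

Replacing $W$ by $\mathrm{vol}(N_{j_0})^{-1}\Av_{j_0}W$ does not change $\Av_jW$ for $j\ge j_0$. By Lemma~\ref{lem:stable}, we may thus assume that $|W|\le C\Psi^{1-\eps}$ on each $G_B$. Let $U\subset F^\times$ be a compact open subgroup such that $W$ is right invariant under $a_t$ for $t\in U$. Then
\[
\Av_jW(ga_t^{-1})=\int_{N_j}W(gn)\,\psi(-t^2\xi(n))\,dn\qquad(t\in U).
\]
Plancherel's theorem on $F$, together with \eqref{eq:tau} and Lemma~\ref{lem:levelp}, gives
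\[
\int_U|\Av_jW(ga_t^{-1})|^2\,dt\le C\,\tau(g)^{2-2\eps}\qquad(g\in G_B\cap\Omega),
\]
uniformly in $j$. As in the proof of Theorem~\ref{thm:regularity}, the $\Av_jW$ are bounded in $L^{1+\delta}_{\mathrm{loc}}(G)$ for $0<\delta<\eps/(1-\eps)$. Hence $J$ belongs to this space.
\end{proof}

\end{document}
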